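\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Rot}{\mathbf{R}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Point Defects of Minimizers of Non-Quadratic Elastic Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the singularities of minimizing $p$-harmonic maps from $n$-dimensional domains into $\S^{n-1}$, for every $n\geq 3$ and every $n-1\leq p<n$. Up to isometries, the radial hedgehog $x/|x|$ is the only non-constant tangent map, and the only non-constant minimizer on the whole space. This extends the theorem of Brezis, Coron and Lieb ($n=3$, $p=2$). In three dimensions, the classification also holds for $p_0<p<2$, where $p_0\approx 1.7044$. In this range, we deduce that the limiting point defects of the Landau-de Gennes model with a subquadratic elastic energy are hedgehogs. By contrast, when $p$ is close to $1$ the hedgehog can lower its energy by opening into a disclination ring.
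\end{abstract}

\section{Introduction}

A continuum theory for nematic liquid crystals should predict which defects occur in equilibrium. In the one-constant Oseen-Frank theory, where the state is a unit-vector field and the energy is the Dirichlet integral, this question has a complete answer. Brezis, Coron \& Lieb \cite{BCL} proved that every defect of a minimizer is asymptotic to the radial hedgehog $x/|x|$, up to an orthogonal transformation. In particular, only the topological charges $\pm1$ occur. Almgren \& Lieb \cite{AL} deduced that hedgehogs are the only non-constant minimizers on $\R^3$. These results also describe the point defects of the Landau-de Gennes (LdG) theory, in the limit of vanishing elastic constant studied by Majumdar \& Zarnescu \cite{MZ}.

The gradient is unbounded near a defect, and there the quadratic form of the energy is questionable. Following a proposal of Ball \& Bedford \cite{BB}, Canevari, Majumdar \& Stroffolini \cite{CMS} introduced an LdG model whose elastic energy density $\phi(|\nabla\Q|)$ grows like $|\nabla\Q|^p$, with $1<p<2$. They showed that minimizers converge to a $\phi$-minimizing line field, and pointed to the defects of this field as the object to be understood next. Canevari \& Orlandi \cite{CO} split these defects into a one-dimensional, non-orientable part and a discrete set of points. The charge and the profile of the point defects were left undetermined. Since an arbitrarily small neighbourhood of a defect only sees the leading term of $\phi$, what is needed is a Brezis-Coron-Lieb theorem for the $p$-energy $\int|\nabla u|^p$.

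The regularity theory of Hardt \& Lin \cite{HL} and Luckhaus \cite{Lu} reduces the problem to the classification of homogeneous minimizers, or tangent maps. Few such classifications are available. For $p=2$, Nakajima \cite{Na} treated maps from $\R^4$ to $\S^3$, and Gianocca, Guerra \& Ziener \cite{GGZ} recently treated isolated singularities of maps from $\R^3$ and $\R^4$ to complex projective spaces. For maps from $\R^n$ to $\S^{n-1}$ and $p\neq2$, the planar case was studied by Hardt \& Lin \cite{HL2}, and the asymptotic regime $p\nearrow n$ by Hardt, Lin \& Wang \cite{HLW}. The hedgehog itself is known to minimize the $p$-energy (see \cite{CG,Hong,Li}). To our knowledge, it was not known to be the only minimizing singularity in any explicit range of exponents $p\neq 2$ when $n\geq3$.

We prove that it is, in every dimension $n\geq3$ and for all $n-1\leq p<n$. These are exactly the exponents for which point singularities have finite energy and the energy controls their degree. No assumption is made on the degree, so singularities of degree zero are excluded too. For $n=3$ we also cover the subquadratic exponents $p>p_0\approx1.7044$.

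The second part of the paper returns to the model of \cite{CMS}. For $p_0<p<2$, we show that each point defect of the limiting map is a hedgehog, and that defect cores of the LdG minimizers accumulate at it. Some restriction on $p$ is necessary for hedgehogs to appear in this model: we prove that the hedgehog is a minimizer among line fields when $p$ is close to $2$, but not when $p$ is close to $1$.

The proof in \cite{BCL} starts from the fact that harmonic maps $\S^2\to\S^2$ are conformal, with quantized energy. There is no such description of $p$-harmonic maps between spheres. Nor can we rely on the second variation, which does not exclude higher degrees even for $p=2$.

We compare a minimizer $u$ with the maps $(u-\zeta a)/|u-\zeta a|$, where $\zeta$ is a scalar function and $a\in\R^n$. Averaging over such shifted projections is a device of Hardt, Kinderlehrer \& Lin \cite{HKL,HL}, and averaging over rotations of the target is already used in \cite{BCL}. The main point here is that the weight $|a|^{p-2n}\,\d a$ on all of $\R^n$ gives an upper bound for the energy which is an \emph{equality} for the hedgehog. We match it with lower bounds that hold for every non-constant critical point. For $n=3$ and $p>2$, the lower bound is topological and adapts an argument of Solomon \cite{So}. In the other cases it comes from the Bochner formula, in the tradition of Schoen \& Uhlenbeck \cite{SU}, with a Kato inequality of the kind found by Gastel, Mazowiecka \& Mi\'skiewicz \cite{GMM} and Mazowiecka, Mi\'skiewicz \& Tokarczuk \cite{MMT}. For $n\geq4$ we add the sharp Sobolev inequality, as is done in other gap theorems (see e.g.\ \cite{GKS}).

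The classification for $n=3$ and $1<p\leq p_0$ remains open, and the value $p_0$ comes from the method. We do not study the non-orientable defects.

\section{Setting of the problem and statement of the main results}

Let $\Omega\subseteq\R^n$ be open. A map $u\in W^{1,p}_{\mathrm{loc}}(\Omega;\S^{n-1})$ is a \emph{$p$-minimizer} if
\[
 \int_B|\nabla u|^p\leq\int_B|\nabla v|^p
\]
for every ball $B\subset\!\subset\Omega$ and every $v\in W^{1,p}(B;\S^{n-1})$ with the same trace as $u$. A \emph{tangent map} is a $p$-minimizer on $\R^n$ that is homogeneous of degree $0$. We write $h(x):=x/|x|$. Let $p_0=1.7044\ldots$ be the only solution in $(1,2)$ of
\begin{equation}\label{p0}
 (p-1)(3-p)^2=4(2-p).
\end{equation}
The left-hand side is larger than the right-hand side for $p_0<p<2$. We assume that
\begin{equation}\label{range}
 n\geq3\ \text{ and }\ n-1\leq p<n,\qquad\text{or}\qquad n=3\ \text{ and }\ p_0<p<2 .
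\end{equation}
Our main result is the following.

\begin{theorem}\label{th:main}
Assume \eqref{range}, and let $u\colon\R^n\to\S^{n-1}$ be a non-constant $p$-minimizer. Then there exist $x_0\in\R^n$ and $\Rot\in\mathrm{O}(n)$ such that
\[
 u(x)=\Rot\,\frac{x-x_0}{|x-x_0|}.
\]
\end{theorem}

\begin{corollary}\label{cor:local}
Assume \eqref{range}, and let $x_0$ be a singular point of a $p$-minimizer $u\colon\Omega\to\S^{n-1}$. Then every tangent map of $u$ at $x_0$ has the form $\Rot h$ with $\Rot\in\mathrm O(n)$, and $u$ has degree $\pm1$ on small spheres around $x_0$.
\end{corollary}

We now describe the model of \cite{CMS}. Let $\Omega\subset\R^3$ be a bounded, smooth domain and let $S_0$ be the space of symmetric, traceless $3\times3$ matrices. For $\Q\colon\Omega\to S_0$ and $L>0$, the energy is
\begin{equation}\label{LdG}
 \int_\Omega\phi(|\nabla\Q|)+\frac1Lf_B(\Q),\qquad
 f_B(\Q)=-\frac A2\tr\Q^2-\frac B3\tr\Q^3+\frac C4(\tr\Q^2)^2+\mathrm{const},
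\end{equation}
with $A,B,C>0$. The potential attains its minimum value $0$ on
\[
 \NN=\{s_+(\n\otimes\n-\mathbf I/3)\colon\n\in\S^2\}\simeq\R\mathrm P^2,
\]
where $s_+=s_+(A,B,C)>0$. The assumptions on $\phi$ are the following.
\begin{enumerate}[label=(H\textsubscript{\arabic*})]
 \item $\phi\in C^1[0,\infty)\cap C^2(0,\infty)$, $\phi(0)=\phi'(0)=0$, and $\phi''>0$ on $(0,\infty)$.
 \item The ratio $t\phi''(t)/\phi'(t)$ lies between two positive constants.
 \item For some $c,\gamma>0$, we have $|\phi''(t+s)-\phi''(t)|\leq c\,\phi''(t)(|s|/t)^\gamma$ whenever $|s|<t/2$.
 \item For some $p\in(1,2)$, the function $t\phi'(t)-p\phi(t)$ is bounded.
\end{enumerate}
These are the hypotheses of \cite{CMS}, except that the bound in (H\textsubscript4) is two-sided, as in \cite{CO}. They hold for $\phi(t)=t^p$ and for the model example $\phi(t)=(c+t^2)^{p/2}-c^{p/2}$. Integrating $(t^{-p}\phi)'$ shows that
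\begin{equation}\label{power}
 \phi(t)=\kappa t^p+\mathrm O(1)\qquad\text{for some }\kappa>0 .
\end{equation}

Fix a boundary datum $\Q_b\in W^{1,p}(\Omega;\NN)$, and let $\Q_L$ minimize \eqref{LdG}. By \cite{CMS}, each $\Q_L$ is continuous in $\Omega$. Moreover, along a sequence $L_j\to0$, the maps $\Q_{L_j}$ converge to a \emph{$\phi$-minimizing map} $\Q_0$, that is, a minimizer of $\int_\Omega\phi(|\nabla\Q|)$ among $\NN$-valued maps with trace $\Q_b$. The convergence is locally uniform outside the closed set
\[
 S[\Q_0]:=\Big\{x\in\Omega\colon\liminf_{r\to0}r^{p-3}\int_{B(x,r)}\phi(|\nabla\Q_0|)>0\Big\}.
\]
Let $\Sigma$ be the set of points in no neighbourhood of which $\Q_0$ can be written as $s_+(\n\otimes\n-\mathbf I/3)$ with a director $\n\in W^{1,p}$. By \cite{CO}, $\Sigma$ is a closed subset of $S[\Q_0]$, it is empty or has Hausdorff dimension one, and $S[\Q_0]\setminus\Sigma$ is locally finite in $\Omega\setminus\Sigma$. We call the elements of $S[\Q_0]\setminus\Sigma$ the \emph{point defects} of $\Q_0$.

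\begin{theorem}\label{th:LdG}
Suppose that $\phi$ satisfies {\rm(H\textsubscript1)--(H\textsubscript4)} with $p_0<p<2$. Let $x_0$ be a point defect of $\Q_0$, and let $\n$ be a director for $\Q_0$ near $x_0$. Then:
\begin{enumerate}[label=(\roman*)]
 \item $\min_{\Rot\in\mathrm O(3)}\|\n(x_0+r\,\cdot)-\Rot h\|_{W^{1,p}(B_1)}\to0$ as $r\to0$;
 \item $\n$ has degree $\pm1$ on small spheres around $x_0$;
 \item for large $j$ there are points $x_j\to x_0$ at which the two largest eigenvalues of $\Q_{L_j}$ coincide. That is, $\Q_{L_j}(x_j)$ is isotropic or negatively uniaxial.
\end{enumerate}
\end{theorem}

The next result shows that point defects do occur in the subquadratic model. It also shows that they cannot be hedgehogs when $p$ is close to $1$, because blow-up limits of $\Q_0$ minimize the $p$-energy among $\NN$-valued maps.

\begin{proposition}\label{prop:ring}
Let $\phi(t)=t^p$, $\Omega=B_1$ and $\Q_b=\Q_h:=s_+(h\otimes h-\mathbf I/3)$. There exist $1<p_1\leq p_2<2$ such that $\Q_h$ is $\phi$-minimizing for $p_2<p<2$, and is not $\phi$-minimizing for $1<p<p_1$.
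\end{proposition}

\subsection{Notation, regularity of minimizers}

We write $t_+:=\max\{t,0\}$ and
\[
 \Theta_u(x,r):=r^{p-n}\int_{B(x,r)}|\nabla u|^p .
\]
We use the following results of \cite{HL,Lu}. The first three hold for $p$-minimizers with values in any closed manifold.
\begin{enumerate}[label=(R\textsubscript{\arabic*})]
 \item The function $\Theta_u(x,\cdot)$ is non-decreasing. If it is constant, then $u$ is homogeneous of degree $0$ about $x$.
 \item A sequence of $p$-minimizers with locally bounded energy has a subsequence that converges strongly in $W^{1,p}_{\mathrm{loc}}$ to a $p$-minimizer. The same is true, with the same proof, if minimality on each ball only holds up to an additive error that tends to zero.
 \item A $p$-minimizer is locally $C^{1,\alpha}$ outside its singular set $\{x\colon\Theta_u(x,0^+)>0\}$. Blow-ups at a singular point subconverge to non-constant tangent maps. For $p$-minimizers, the convergence in (R\textsubscript2) is locally uniform away from the singular set of the limit.
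 \item Under \eqref{range}, the singular set of a $p$-minimizer with values in $\S^{n-1}$ is discrete. This is \cite[Theorem~4.5]{HL}. When $p<2$, it uses the fact that tangent maps $\R^2\to\S^2$ are constant \cite[Lemma~16]{CMS}.
\end{enumerate}

\section{Classification of minimizers}

The aim of this section is to prove the following proposition, from which Theorem~\ref{th:main} is deduced in Section~\ref{sect:entire}.

\begin{proposition}\label{prop:cones}
Assume \eqref{range}. Every non-constant tangent map is equal to $\Rot h$ for some $\Rot\in\mathrm O(n)$.
\end{proposition}

\subsection{Preliminaries}

We set
\[
 k:=n-1,\qquad q:=p/2,\qquad\nu:=q-1 .
\]
Integrals over $\S^k$ are taken with respect to the uniform \emph{probability} measure. Let $u(x)=w(x/|x|)$ be a non-constant tangent map, and let $\sigma:=|\nabla w|$. By (R\textsubscript3) and (R\textsubscript4), $w\colon\S^k\to\S^k$ is a $C^{1,\alpha}$ weak solution of
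\begin{equation}\label{EL}
 -\div(\sigma^{p-2}\nabla w)=\sigma^pw .
\end{equation}
By Schauder theory, $w$ is smooth on the open set $\{\sigma>0\}$. Let $\sigma_1,\dots,\sigma_k$ be the singular values of $\nabla w$, and define the continuous functions
\[
 \lambda:=\frac{\sigma^2}{k},\qquad
 V:=\frac{\sigma^4-\sum_i\sigma_i^4}{(k-1)\sigma^2},
\]
with $V:=0$ where $\sigma=0$. We have $0\leq V\leq\lambda$, and $V=\lambda$ if and only if all the $\sigma_i$ are equal. It is enough to prove that
\begin{equation}\label{goal}
 \lambda=V=1\qquad\text{on }\S^k .
\end{equation}
Indeed, $w$ is then a local isometry of $\S^k$, hence an element of $\mathrm O(n)$ because $k\geq2$.

For a unit vector $e\in T_w\S^k$ we put $X(e):=|(\nabla w)^{\mathsf T}e|^2$, and we denote by $\av{\cdot}$ the average over $e$. In a suitable basis, $X=\sum_i\sigma_i^2e_i^2$. From $\av{e_i^2e_j^2}=(1+2\delta_{ij})/(k(k+2))$ we obtain
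\begin{equation}\label{variance}
 \av{X}=\lambda,\qquad\av{(X-\lambda)^2}=\frac{2(k-1)}{k+2}\,\lambda(\lambda-V).
\end{equation}
We will also use the inequality
\begin{equation}\label{bernoulli}
 (1+s)^q\leq(1+s)(1+\nu s)=1+qs+\nu s^2\qquad\text{for }s\geq-1,\ 1\leq q\leq2 .
\end{equation}

\subsection{A sharp comparison inequality}

\begin{proposition}\label{prop:compare}
\begin{enumerate}[label=(\roman*)]
 \item If $p\geq2$, then
 \begin{equation}\label{upper}
  \int_{\S^k}\Phi\geq0,\qquad\text{where }\ \Phi:=k^{-\nu}\Big(\av{(\sigma^2+1-X)^q}-\sigma^p\Big).
 \end{equation}
 \item If $n=3$ and $p<2$, then every Lipschitz function $f\geq0$ with compact support in $\{\sigma>0\}$ satisfies
 \begin{equation}\label{hardy}
  \int_{\S^2}\sigma^{p-2}(\sigma^2-2)f^2\leq\frac{8}{(3-p)^2}\int_{\S^2}\sigma^{p-2}|\nabla f|^2 .
 \end{equation}
\end{enumerate}
\end{proposition}

For the hedgehog, equality holds in \eqref{upper}, and in \eqref{hardy} with $f=1$.

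\begin{proof}
\textbf{Step 1: the competitors.} Let $\zeta\geq0$ be a Lipschitz function with compact support in $\R^n\setminus\{0\}$, and set
\[
 u_a:=\frac{u-\zeta a}{|u-\zeta a|}\qquad\text{for }a\in\R^n .
\]
Since $p<n$, the integral of $|u(x)-\zeta(x)a|^{-p}$ over $a$ in a fixed ball is bounded uniformly in $x$. By Fubini's theorem, $|u-\zeta a|^{-p}$ is locally integrable in $x$ for a.e.\ $a$. For such $a$, the map $u_a$ belongs to $W^{1,p}_{\mathrm{loc}}$ and is a competitor for $u$. Its gradient equals $\nabla u$ a.e.\ on $\{\zeta=0\}$.

At a point where $\zeta>0$, we write
\[
 \eta:=\frac{\nabla\zeta}{\zeta},\qquad b:=\zeta a,\qquad
 \omega:=\frac{u-b}{|u-b|}=u\cos\alpha+e\sin\alpha,
\]
with $\alpha\in[0,\pi]$ and $e$ a unit vector orthogonal to $u$. The vectors $u$ and $b$ have the same projection onto $\omega^\perp$. Therefore $|\nabla u_a|^2=|u-b|^{-2}N$, where
\begin{equation}\label{N}
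\begin{split}
 N&:=|(\mathbf I-\omega\otimes\omega)(\nabla u-u\otimes\eta)|^2\\
 &\phantom{:}=|\nabla u|^2+\sin^2\!\alpha\,\big(|\eta|^2-|(\nabla u)^{\mathsf T}e|^2\big)
 +2\sin\alpha\cos\alpha\ \eta\cdot(\nabla u)^{\mathsf T}e .
\end{split}
\end{equation}
The minimality of $u$ gives, for a.e.\ $a$,
\[
 \int_{\{\zeta>0\}}\big(|u-b|^{-p}N^q-|\nabla u|^p\big)\,\d x\geq0 .
\]

\textbf{Step 2: averaging.} We integrate this inequality against the measure $|a|^{p-2n}\,\d a$, which is finite on $\{|a|>\varepsilon\}$, and change variable to $b$. The angle $\alpha$ and the measure $\d\mu(b):=|u-b|^{-p}|b|^{p-2n}\,\d b$ are invariant under the orthogonal maps that fix $u$, so we may also average over $e$ with $\alpha$ fixed. This yields
\begin{equation}\label{averaged}
 0\leq\int_{\{\zeta>0\}}\zeta^{n-p}\Big\{\int_{|b|>\varepsilon\zeta}\big(\av{N^q}-|\nabla u|^p\big)\,\d\mu(b)+A(\varepsilon\zeta)|\nabla u|^p\Big\}\,\d x,
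\end{equation}
where
\[
 A(\delta):=\int_{|b|>\delta}\big(|u-b|^{-p}-1\big)|b|^{p-2n}\,\d b
 =\int_{|c|<1/\delta}\big(|c-u|^{-p}-|c|^{-p}\big)\,\d c .
\]
The last equality comes from the inversion $c=b/|b|^2$, for which $|u-b|=|u-c|/|c|$. This is the reason for the choice of the weight. The function $g(v):=\int_{B_1}|c-v|^{-p}\,\d c$ is smooth and even near $v=0$, and $p>n-2$. Hence
\[
 A(\delta)=\delta^{p-n}\big(g(\delta u)-g(0)\big)=\mathrm O(\delta^{p+2-n})\to0\qquad\text{as }\delta\to0 .
\]
Moreover $\sin\alpha\leq|b|$, so $\int_{\R^n}\sin^2\!\alpha\,\d\mu$ is a finite, positive constant. Letting $\varepsilon\to0$ in \eqref{averaged}, we obtain the following by dominated convergence. If $W=W(x)$ is a function such that $\zeta^{n-p}W$ is bounded, then
\begin{equation}\label{principle}
 \av{N^q}-|\nabla u|^p\leq W\sin^2\!\alpha\ \text{ for all }\alpha
 \qquad\Longrightarrow\qquad\int_{\{\zeta>0\}}\zeta^{n-p}W\,\d x\geq0 .
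\end{equation}

\textbf{Step 3: the choice of $\zeta$.} Fix a non-zero function $0\leq\chi\in C_c^\infty(\R)$ and $T>0$, and let $s:=T^{-1}\log|x|$.

For (i), take $\zeta:=|x|^{-1}\chi(s)^{M}$ with $M:=p/(n-p)\geq1$. Since $\eta$ is radial, the last term of \eqref{N} vanishes. By convexity of $t\mapsto t^q$, we can apply \eqref{principle} with
\[
 W=\av{\big(|\nabla u|^2+|\eta|^2-|(\nabla u)^{\mathsf T}e|^2\big)^q}-|\nabla u|^p .
\]
In polar coordinates, the conclusion reads
\[
 \int_\R\int_{\S^k}\Big\{\av{\big(\chi^2(\sigma^2-X)+(\chi-M\chi'/T)^2\big)^q}-\chi^p\sigma^p\Big\}\,\d s\geq0 ,
\]
and \eqref{upper} follows as $T\to\infty$.

For (ii), take $\zeta:=F^{2/(3-p)}$ with $F:=|x|^{(p-3)/2}\chi(s)f(x/|x|)$. Now $t\mapsto t^q$ is concave, so $N^q-|\nabla u|^p\leq q|\nabla u|^{p-2}(N-|\nabla u|^2)$. The last term of \eqref{N} has zero average. We can therefore apply \eqref{principle} with $W=q|\nabla u|^{p-2}(|\eta|^2-|\nabla u|^2/2)$. Since $\zeta^{3-p}|\eta|^2=4|\nabla F|^2/(3-p)^2$, we obtain
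\[
 \int_\R\int_{\S^2}\sigma^{p-2}\Big\{\frac{8\chi^2|\nabla f|^2}{(3-p)^2}
 +2\Big(\chi-\frac{2\chi'}{(3-p)T}\Big)^2f^2-\chi^2\sigma^2f^2\Big\}\,\d s\geq0 ,
\]
and \eqref{hardy} follows as $T\to\infty$.
\end{proof}

\subsection{Lower bounds for critical points}

In this subsection we only use that $w$ is a non-constant $C^{1,\alpha}$ solution of \eqref{EL}.

\begin{lemma}\label{lemma:area}
If $k=2$, then $J:=\sigma_1\sigma_2$ satisfies $\int_{\S^2}J\geq1$.
\end{lemma}

\begin{proof}
We first show, as in \cite{So}, that the image of $w$ meets every pair of antipodal points. Otherwise, after a rotation, $w_1+iw_2=\rho\exp(i\vartheta)$ with $\rho>0$ and $\vartheta\in C^1(\S^2;\R)$. Testing \eqref{EL} with $\vartheta\,(-w_2,w_1,0)$ gives
\[
 \int_{\{\sigma>0\}}\sigma^{p-2}\rho^2|\nabla\vartheta|^2=0 .
\]
Thus $\vartheta$ is constant, and $w$ takes values in an open hemisphere. But \eqref{EL} implies $\int_{\S^2}\sigma^pw=0$, so $\sigma\equiv0$, a contradiction.

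For a.e.\ $y\in\S^2$, both $y$ and $-y$ are regular values, and each has a number of preimages congruent to $\deg w$ modulo $2$. The set $w^{-1}\{y,-y\}$ therefore has an even, positive number of elements. The lemma follows from the area formula.
\end{proof}

\begin{lemma}\label{lemma:bochner}
\begin{enumerate}[label=(\roman*)]
\item If $k=2$ and $p<2$, then
\begin{equation}\label{B0}
 \int_{\S^2}\sigma^{2-p}(V-1)\geq(2-p)(p-1)\int_{\{\sigma>0\}}\sigma^{-p}|\nabla\sigma|^2 .
\end{equation}
\item If $p\geq k\geq3$, then
\begin{gather}
 (k-1)\int_{\S^k}\sigma^{p-1}(V-1)\geq(p-1)\int_{\{\sigma>0\}}\sigma^{p-3}|\nabla\sigma|^2,\label{B1}\\
 \int_{\S^k}\lambda^\nu(V-1)\geq0 .\label{B2}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m:=p-2$. We work on $\{\sigma>0\}$, and denote by $H$ the covariant Hessian of $w$ and by $\tau$ its trace. Let $P:=\nabla w/\sigma$, let $v$ be a unit vector such that $\nabla\sigma=|\nabla\sigma|v$, and let $t:=|Pv|^2\in[0,1]$. Equation \eqref{EL} says that $\tau=-m|\nabla\sigma|Pv$.

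Let $H^\circ$ be the trace-free part of $H$, and let $E$ be the symmetric, trace-free part of the vector-valued tensor $(P_iv_j)_{ij}$. From $\nabla_j\sigma=\sum_iH_{ij}\cdot P_i$ we find
\[
 H^\circ\cdot E=|\nabla\sigma|-\frac{\tau\cdot Pv}{k}=\Big(1+\frac{mt}{k}\Big)|\nabla\sigma|,
 \qquad|E|^2=\frac{1+t}2-\frac tk .
\]
Since $|H|^2=|H^\circ|^2+|\tau|^2/k$, the Cauchy-Schwarz inequality gives the Kato-type inequality (compare \cite{GMM,MMT})
\begin{equation}\label{kato}
 |H|^2-|\tau|^2\geq K(t)|\nabla\sigma|^2,\qquad
 K(t):=\frac{2(k+mt)^2}{k\,(k+(k-2)t)}-\frac{k-1}{k}\,m^2t .
\end{equation}

By the Bochner formula, the vector field $Y:=\sigma\nabla\sigma-(\nabla w)^{\mathsf T}\tau$ satisfies
\[
 \div Y=|H|^2-|\tau|^2-(k-1)\sigma^2(V-1),\qquad Y\cdot\nabla\sigma=\sigma(1+mt)|\nabla\sigma|^2\geq0 .
\]
Let $\gamma>-2$, and let $\psi\geq0$ be a smooth, non-decreasing function that vanishes near $0$. We integrate $\div(\psi(\sigma)\sigma^\gamma Y)$ over $\S^k$ and drop the non-negative term that contains $\psi'$:
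\[
 (k-1)\int_{\S^k}\psi(\sigma)\sigma^{\gamma+2}(V-1)\geq\int_{\S^k}\psi(\sigma)\sigma^\gamma K_\gamma(t)|\nabla\sigma|^2,
 \qquad K_\gamma(t):=K(t)+\gamma(1+mt).
\]
If $K_\gamma\geq0$ on $[0,1]$, we may let $\psi$ increase to the indicator function of $(0,\infty)$. It remains to bound $K_\gamma$ from below.

In case (i), take $\gamma=-p$ and write $\ell:=2-p$. Then
\[
 K_{-p}(t)=\ell(1-\ell t)-\tfrac12\ell^2t(1-t)=\ell(1-\ell)+\ell^2(1-t)(1-t/2)\geq(2-p)(p-1).
\]
In case (ii) we have $m\geq k-2$, so the first term of $K(t)$ is at least $2+2mt/k$. Hence
\[
 K_\gamma(t)\geq2+\gamma+mt\,(\gamma-m+p/k).
\]
As $p\geq k$, we obtain $K_{p-3}(t)\geq p-1$ and $K_{p-4}(t)\geq m(1-t)\geq0$. These give \eqref{B1} and \eqref{B2}.
\end{proof}

For $k\geq3$ and $k\leq p<k+1$, we have
\[
 1-\frac1{(k-1)^2}\leq D_*:=\frac{k(p-2)}{(k-1)(p-1)}<1 .
\]
We set $D:=3/4$ if $k=3$ and $D:=D_*$ if $k\geq4$. Thus $D\leq D_*$ in both cases. We define the convex function
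\[
 G(V):=D\Big[\Big(1+\frac{V-1}{D}\Big)_+^q-1\Big],
\]
and note that $G(0)=-D$.

\begin{lemma}\label{lemma:gap}
If $k\geq3$, then $\int_{\S^k}G(V)\geq0$.
\end{lemma}

\begin{proof}
Let $f:=\sigma^{(p-1)/2}$. By \eqref{B1}, the Lipschitz functions $(f-\varepsilon)_+$ are bounded in $W^{1,2}$. So $f\in W^{1,2}(\S^k)$ and
\[
 (k-1)\int_{\S^k}f^2(V-1)\geq\frac4{p-1}\|\nabla f\|_{L^2}^2 .
\]
The sharp Sobolev inequality \cite{BV,Be} states that
\[
 \|f\|_{L^r}^2-\|f\|_{L^2}^2\leq\frac{r-2}{k}\|\nabla f\|_{L^2}^2\qquad\text{for }2<r\leq\frac{2k}{k-2}.
\]
We take $r=2p/(p-2)$. The left-hand side is non-negative, so $\int f^2(V-1)\geq D(\|f\|_{L^r}^2-\|f\|_{L^2}^2)$. By H\"older's inequality,
\[
 D\|f\|_{L^r}^2\leq\int_{\S^k}f^2(V-1+D)\leq\|f\|_{L^r}^2\,\|(V-1+D)_+\|_{L^q}.
\]
Since $f\not\equiv0$, the lemma follows.
\end{proof}

\subsection{Tangent maps in three dimensions}

\begin{proof}[Proof of Proposition~\ref{prop:cones} for $n=3$]
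The case $p=2$ is proved in \cite{BCL}.

\textbf{Case I: $p_0<p<2$.} Let $\ell:=2-p$. The integral $M:=\int_{\{\sigma>0\}}\sigma^{-p}|\nabla\sigma|^2$ is finite by \eqref{B0}. We apply \eqref{hardy} to $f=(\sigma^\ell-\varepsilon)_+$ and let $\varepsilon\to0$. Together with \eqref{B0} and $V\leq\lambda$, this gives
\[
 \ell(p-1)M\leq\int_{\S^2}\sigma^\ell(V-1)\leq\int_{\S^2}\sigma^\ell(\lambda-1)\leq\frac{4\ell^2}{(3-p)^2}M .
\]
Since $p>p_0$, we must have $M=0$. Thus $\sigma$ is a positive constant, and both integrals above vanish. Hence $\lambda=1$ and $V=1$.

\textbf{Case II: $2<p<3$.} Here $\sigma^2-X$ has the same distribution as $X$. Using convexity, then \eqref{bernoulli} and \eqref{variance}, we obtain
\[
 \Phi=2^{-\nu}\av{(1+X)^q}-2\lambda^q\leq1+\av{X^q}-2\lambda^q\leq1-\lambda^q+\frac\nu2\lambda^\nu(\lambda-V).
\]
On the other hand, $J^2=\lambda V$ and $q<2$, so by concavity
\[
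 J^q=(\lambda V)^{q/2}\leq\lambda^q-\frac q2\lambda^\nu(\lambda-V).
\]
Adding these inequalities and using \eqref{upper}, we find
\[
 \int_{\S^2}J^q+\frac12\int_{\S^2}\lambda^\nu(\lambda-V)\leq1 .
\]
By Lemma~\ref{lemma:area} and Jensen's inequality, $\int_{\S^2}J^q\geq1$, with equality only if $J\equiv1$. Therefore $J\equiv1$ and $V\equiv\lambda$, which is \eqref{goal}.
\end{proof}

\subsection{Tangent maps in higher dimensions}

For $k\geq3$ we combine \eqref{upper}, \eqref{B2} and Lemma~\ref{lemma:gap} by means of a pointwise inequality. Set
\[
 \beta:=0\quad\text{if }k=3,\qquad\beta:=\frac{6\nu}{10\nu+15}\quad\text{if }k\geq4,\qquad\theta:=1-\beta>\frac25 .
\]

\begin{lemma}\label{lemma:algebra}
If $k\geq3$ and $k\leq p<k+1$, then at every point of $\S^k$
\[
 \Phi+\beta q\lambda^\nu(V-1)+\theta\,G(V)\leq0,
\]
with equality only if $\lambda=V=1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cones} for $n\geq4$]
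Each of the three terms in Lemma~\ref{lemma:algebra} has a non-negative integral. So equality holds everywhere, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:algebra}]
Let $z:=\lambda+(1-\lambda)/k$, so that $\sigma^2+1-X=kz+(\lambda-X)$. We have
\begin{equation}\label{z}
 (k-1)\lambda\leq kz,\qquad k(z^q-\lambda^q)\leq qz^\nu(1-\lambda),
\end{equation}
the latter by convexity. In each of the two cases below, we bound the expression in the lemma by a function $\Psi(\lambda,V)$ that is convex in $V\in[0,\lambda]$. It then suffices to prove that
\begin{equation}\label{endpoints}
 \Psi(\lambda,0)<0\ \text{ for }\lambda\geq0,\qquad\Psi(\lambda,\lambda)<0\ \text{ for }\lambda\neq1,\qquad\Psi(1,1)=0 .
\end{equation}
The last equality will be evident.

\medskip
\textbf{Case I: $k=3$.} Here $1/2\leq\nu<1$. By \eqref{bernoulli} and \eqref{variance}, we can take
\[
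 \Psi(\lambda,V):=3(z^q-\lambda^q)+\tfrac4{15}\,\nu z^{\nu-1}\lambda(\lambda-V)+G(V).
\]
For $\lambda\leq1$, let $c:=(\lambda+z)/2=(1+5\lambda)/6$. Then $\lambda\leq c\leq z$, and the concavity of $s\mapsto s^\nu$ gives
\begin{equation}\label{mid}
 3(z^q-\lambda^q)\leq3q(z-\lambda)c^\nu=\tfrac65\,q(1-c)c^\nu .
\end{equation}

\emph{The endpoint $V=0$.} If $\lambda\leq1$, then $z^{\nu-1}\lambda^2\leq c^q$. Using \eqref{mid} and maximizing over $c$, we get
\[
 \Psi(\lambda,0)+\frac34\leq\frac65\,qc^\nu-\Big(\frac65+\frac{14\nu}{15}\Big)c^q
 \leq\frac65\Big(\frac{9\nu}{9+7\nu}\Big)^\nu\leq\frac{18}{25}<\frac34 .
\]
For the third inequality, note that $\nu\log\frac{9\nu}{9+7\nu}$ has second derivative $81/(\nu(9+7\nu)^2)>0$, so it is enough to check $\nu=1/2$ and $\nu=1$. If $\lambda\geq1$, then \eqref{z} and $z^\nu\leq\lambda$ give
\[
 \Psi(\lambda,0)+\frac34\leq z^\nu\Big(\frac32(1-\lambda)+\frac25\lambda\Big)\leq\lambda\Big(\frac32-\frac{11}{10}\lambda\Big)_+\leq\frac25 .
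\]

\emph{The endpoint $V=\lambda$.} Let $y:=(4\lambda-1)/3$, so that $G(\lambda)=\frac34(y_+^q-1)$. The right-hand side of \eqref{mid} is at most $\frac65(1+1/\nu)^{-\nu}\leq6/(5\sqrt3)<0.693$. If $\lambda\leq3/8$, then $\frac34y_+^q\leq\frac34\,6^{-3/2}<0.052$, and so $\Psi(\lambda,\lambda)<0$. For $\lambda\geq3/8$, we compute
\[
 \frac{\d}{\d\lambda}\Psi(\lambda,\lambda)=q\,(2z^\nu+y^\nu-3\lambda^\nu).
\]
This is negative for $\lambda>1$, by concavity, since $(2z+y)/3=(1+8\lambda)/9<\lambda$. It is positive for $3/8\leq\lambda<1$, by the arithmetic-geometric mean inequality, since
\[
 27(z^2y-\lambda^3)=(1-\lambda)(11\lambda^2-\lambda-1)>0 .
\]
This proves \eqref{endpoints}.

\medskip
\textbf{Case II: $k\geq4$.} Here $\nu\geq1$ and $k>2\nu+1$. By \eqref{z}, $(\lambda-X)/(kz)\leq1/(k-1)$, and we have $0\leq q-2\leq(k-1)/2$. Since $\int_0^1(1-r)\exp(r/2)\,\d r<3/5$, Taylor's formula gives
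\[
 \av{(kz+\lambda-X)^q}\leq(kz)^q+\tfrac35\,q\nu(kz)^{q-2}\av{(X-\lambda)^2}.
\]
Using \eqref{variance}, \eqref{z} and $k+2>2\nu+3$, we obtain $\Phi\leq k(z^q-\lambda^q)+\beta qz^\nu(\lambda-V)$. So we can take
\[
 \Psi(\lambda,V):=k(z^q-\lambda^q)+\beta qz^\nu(\lambda-V)+\beta q\lambda^\nu(V-1)+\theta\,G(V).
\]

\emph{The endpoint $V=0$.} By \eqref{z},
\[
 \Psi(\lambda,0)+\theta D\leq q\big[\theta(1-\lambda)z^\nu+\beta(z^\nu-\lambda^\nu)\big].
\]
The right-hand side is non-positive if $\lambda\geq1$. Suppose that $\lambda<1$, and set $d:=\beta/(\theta k)$. By convexity,
\[
 z^\nu-\lambda^\nu\leq\nu z^{\nu-1}\frac{1-\lambda}k,\qquad z^{\nu-1}(z+\nu d)\leq(z+d)^\nu .
\]
Since $1-\lambda=\frac{k}{k-1}(1-z)$, we deduce, after maximizing over $z$,
\[
 \Psi(\lambda,0)+\theta D\leq\frac{\theta k}{k-1}\,q(1-z)(z+d)^\nu\leq\frac{\theta k}{k-1}\,(1+d)^q\Big(1+\frac1\nu\Big)^{-\nu}.
\]
Now $\frac{k}{(k-1)D}=1+\frac1{2\nu}$, so it is enough to show that
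\begin{equation}\label{logs}
 \log\Big(1+\frac1{2\nu}\Big)+qd<\nu\log\Big(1+\frac1\nu\Big).
\end{equation}
The trapezoid and midpoint rules for $\int\d s/s$, and the bound $k>2\nu+1$, give
\[
 \log\Big(1+\frac1{2\nu}\Big)\leq\frac{1+1/(4\nu)}{2\nu+1},\qquad
 \nu\log\Big(1+\frac1\nu\Big)\geq\frac{2\nu}{2\nu+1},\qquad
 qd\leq\frac{6\nu(\nu+1)}{(4\nu+15)(2\nu+1)} .
\]
Thus \eqref{logs} follows from $\frac54+\frac{6\nu(\nu+1)}{4\nu+15}<2\nu$. This is equivalent to $2\nu^2+19\nu>75/4$, which holds for $\nu\geq1$.

\emph{The endpoint $V=\lambda$.} Let $\varepsilon:=1/D-1$. Then
\[
 0<\varepsilon\leq\frac1{k(k-2)}\leq\frac18,\qquad q\varepsilon\leq\frac5{16},\qquad1+\frac{\lambda-1}D=\lambda-\varepsilon(1-\lambda).
\]
For $s\in\R$, Taylor's formula reads
\begin{gather*}
 (\lambda+s(1-\lambda))_+^q=\lambda^q+q\lambda^\nu s(1-\lambda)+q\nu s^2(1-\lambda)^2I(s),\\
 I(s):=\int_0^1(1-r)\big(\lambda+rs(1-\lambda)\big)_+^{q-2}\,\d r,
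\end{gather*}
where $t_+^0$ stands for the indicator function of $\{t>0\}$. We use it with $s=1/k$, $s=1$ and $s=-\varepsilon$. The first-order terms cancel, because $\beta+\theta=1$ and $D(1+\varepsilon)=1$. We are left with
\[
 \Psi(\lambda,\lambda)=q\nu(1-\lambda)^2\Big[\frac1kI(1/k)-\theta D\big(I(1)-\varepsilon^2I(-\varepsilon)\big)\Big].
\]
If $\lambda<1$, then $I$ is non-decreasing, and the bracket is at most
\[
 I(1)\Big(\frac1k-\theta(1-\varepsilon)\Big)\leq I(1)\Big(\frac14-\frac25\cdot\frac78\Big)<0 .
\]
If $\lambda>1$, then
\[
 I(1/k)\leq\frac{\lambda^{q-2}}2,\qquad I(1)\geq\frac{\lambda^{q-2}}q,\qquad I(-\varepsilon)\leq\frac{\lambda^{q-2}}2\exp(q\varepsilon).
\]
Since $\frac q2\varepsilon^2\exp(q\varepsilon)<\frac1{32}$ and $D\geq\frac89$, the bracket is at most
\[
 \frac{\lambda^{q-2}}q\Big(\frac q{2k}-\frac{31}{32}\,\theta D\Big)\leq\frac{\lambda^{q-2}}q\Big(\frac5{16}-\frac{31}{90}\Big)<0 .
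\]
This proves \eqref{endpoints}, and the lemma.
\end{proof}

\subsection{Entire minimizers and the proof of Theorem~\ref{th:main}}\label{sect:entire}

The passage from tangent maps to entire minimizers follows \cite{AL}. It relies on the universal energy bound of \cite{HKL}, whose short proof we recall.

\begin{lemma}\label{lemma:universal}
A $p$-minimizer $u\colon\R^n\to\S^{n-1}$, with $1<p<n$, satisfies $\Theta_u(0,r)\leq C(n,p)$ for all $r>0$.
\end{lemma}

\begin{proof}
Let $E(r):=\int_{B_r}|\nabla u|^p$. By scaling, it suffices to bound $E(1)$. By the extension theorem \cite[Theorem~6.2]{HL} and minimality, $E(r)\leq C\int_{B_r}|\nabla U|^p$ for every $\R^n$-valued map $U$ with the same trace as $u$. Choosing $U(x)=(1-(r-|x|)/\delta)_+\,u(rx/|x|)$, we obtain
\[
 E(r)\leq C\big(\delta E'(r)+\delta^{1-p}\big)\qquad\text{for a.e.\ }r\in(1,2)\text{ and all }0<\delta\leq1/2 .
\]
With $\delta=(2^p+E'(r))^{-1/p}$, this gives $E'\geq cE^{p/(p-1)}-2^p$ on $(1,2)$. As $E(2)$ is finite, $E(1)$ is bounded in terms of $n$ and $p$.
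\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:local}]
The corollary follows from Proposition~\ref{prop:cones}, (R\textsubscript3) and (R\textsubscript4).

Let $u$ be as in the theorem. By (R\textsubscript1) and Lemma~\ref{lemma:universal}, the limit $\Theta_\infty:=\lim_{r\to\infty}\Theta_u(x,r)$ is finite and positive, and it does not depend on $x$. By (R\textsubscript1) and (R\textsubscript2), there is a sequence $r_j\to\infty$ such that $u(r_j\,\cdot)$ converges to a tangent map of density $\Theta_\infty$. This map is a hedgehog, by Proposition~\ref{prop:cones}, so $\Theta_\infty=\Theta_h(0,1)$. The convergence is uniform on $\S^{n-1}$. Hence $u$ cannot be continuous on $\R^n$, for it would have non-zero degree on $\partial B_{r_j}$.

Let $x_0$ be a singular point of $u$. By the corollary, $\Theta_u(x_0,0^+)=\Theta_h(0,1)=\Theta_\infty$. So $\Theta_u(x_0,\cdot)$ is constant and $u(x_0+\cdot)$ is a tangent map. We conclude by Proposition~\ref{prop:cones}.
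\end{proof}

\section{Point defects in the subquadratic Landau-de Gennes model}

Throughout this section, $n=3$ and $1<p<2$. If $\Q=s_+(\n\otimes\n-\mathbf I/3)$, then $|\nabla\Q|=\sqrt2\,s_+|\nabla\n|$.

\begin{proof}[Proof of Theorem~\ref{th:LdG}]
In a small ball around $x_0$, the director $\n$ minimizes $\int\phi(\sqrt2\,s_+|\nabla\n|)$ among unit-vector fields, and it is continuous except at $x_0$. By \eqref{power}, it minimizes the $p$-energy on balls of radius $r$ up to an error $Cr^3$. By \eqref{power} and the almost-monotonicity formula of \cite[Section~3]{CO},
\begin{equation}\label{almostmon}
 \Theta_\n(x,s)\leq\Theta_\n(x,r)+Cr^p
\end{equation}
for $x$ near $x_0$ and small $0<s\leq r$. In particular, $\Theta_0:=\lim_{r\to0}\Theta_\n(x_0,r)$ exists and is finite. It is positive because $x_0\in S[\Q_0]$.

(i) Let $r_i\to0$ and $\n_i:=\n(x_0+r_i\,\cdot)$. These maps have locally bounded energy, and on any fixed ball they minimize the $p$-energy up to an error $\mathrm O(r_i^p)$. By (R\textsubscript2), a subsequence converges strongly in $W^{1,p}_{\mathrm{loc}}(\R^3)$ to a $p$-minimizer $u$ with $\Theta_u(0,\cdot)\equiv\Theta_0$. Thus $u$ is a non-constant tangent map, and $u=\Rot h$ by Proposition~\ref{prop:cones}. As the sequence $r_i$ was arbitrary, (i) follows.

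(ii) For $p<2$, strong convergence in $W^{1,p}$ does not preserve the degree, so we use \eqref{almostmon} again. Fix a small $\rho>0$. Along the subsequence above,
\[
 \sup_{|y|=1}\ \sup_{0<s\leq\rho}\Theta_{\n_i}(y,s)\leq\sup_{|y|=1}\Theta_h(y,\rho)+\mathrm o(1)\leq C\rho^p+\mathrm o(1).
\]
Let $\n_i^s(y)$ be the mean of $\n_i$ over $B(y,s)$. By the Poincar\'e inequality, $|\n_i^s|\geq1/2$ on $\S^2$ for all $0<s\leq\rho$, provided $\rho$ is small and $i$ is large. Hence $\n_i$ and $\n_i^\rho$ are homotopic as maps $\S^2\to\R^3\setminus\{0\}$. Moreover, $\n_i^\rho$ converges uniformly on $\S^2$ to a positive multiple of $\Rot h$. Therefore $\n_i$ has degree $\det\Rot$ on $\S^2$.

(iii) Let $r>0$ be so small that $x_0$ is the only point of $S[\Q_0]$ in $\overline{B(x_0,r)}$. Suppose that the largest eigenvalue of $\Q_{L_j}$ is simple throughout this ball. Then it has a continuous unit eigenvector field on the ball, and this field has degree zero on $\partial B(x_0,r)$. But $\Q_{L_j}\to\Q_0$ uniformly on $\partial B(x_0,r)$, so for large $j$ the field is uniformly close there to $\n$ or to $-\n$. This contradicts (ii). Since $r$ is arbitrarily small, (iii) follows.
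\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ring}]
We rescale the metric of $\NN$ so that $|\nabla\Q|=|\nabla\n|$. The constants below are independent of $p\in(1,2)$.

\textbf{The case of $p$ close to $2$.} Let $\Q$ be a minimizer with trace $\Q_h$. Its energy is at most that of $\Q_h$, hence at most $C$. Fix $x_0\in B_1$, and let $E(r)$ be the $p$-energy of $\Q$ in the convex set $B(x_0,r)\cap B_1$, for $0<r\leq1$. On this set, we compare $\Q$ with the extension of its trace that is homogeneous of degree $0$ about $x_0$. For a.e.\ $r$, this gives
\[
 (3-p)E(r)\leq rE'(r)+C\int_{\partial B_1\cap B(x_0,r)}(1-x\cdot x_0)^{1-p}|x-x_0|^p\,\d\mathscr H^2(x)\leq rE'(r)+Cr^{4-p},
\]
because $1-x\cdot x_0\geq|x-x_0|^2/2$ for $|x|=1$. Thus $(r^{p-3}E)'\geq-C$, and $\Theta_\Q(x_0,0^+)\leq C$ for every $x_0\in B_1$.

Suppose that $\Sigma\neq\emptyset$. Then the singular set has dimension one. Federer's dimension reduction \cite[Section~4]{HL} produces, after two blow-ups, a non-constant $\NN$-valued tangent map $U$ that is invariant along a line. By (R\textsubscript1), $\Theta_U(0,1)\leq C$. On the other hand, the restriction of $U$ to a circle around this line is a closed geodesic of $\NN$, traversed at constant speed, so its length is at least $\pi$. Thus $|\nabla U|\geq1/(2\rho)$, where $\rho$ is the distance from the line, and $\Theta_U(0,1)\geq c/(2-p)$. This is impossible if $p$ is close to $2$.

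For such $p$, then, $\Sigma=\emptyset$. Moreover, $\Q$ is continuous near $\partial B_1$ by the boundary regularity theorem of \cite[Section~5]{HL}. So $\Q$ is continuous on the complement of a finite set in $\overline{B_1}$, which is simply connected. It therefore has a director $\n\in W^{1,p}(B_1;\S^2)$ with $\n=h$ on $\partial B_1$. Since $h$ minimizes the $p$-energy among unit-vector fields \cite{Hong}, the energy of $\Q$ is at least that of $\Q_h$.

\medskip
\textbf{The case of $p$ close to $1$.} We use the disclination ring of Mori \& Nakanishi \cite{MN}, and first compute with $p=1$. Let $(\rho,\vartheta,x_3)$ be cylindrical coordinates, and introduce oblate spheroidal coordinates $\xi>0$, $|\eta|<1$ by
\[
 \rho=\sqrt{(1+\xi^2)(1-\eta^2)},\qquad x_3=\xi\eta,\qquad\d x=(\xi^2+\eta^2)\,\d\xi\,\d\eta\,\d\vartheta .
\]
The unit normal to the ellipsoids $\{\xi=\mathrm{const}\}$ is
\[
 \n=\frac{\xi\sqrt{1-\eta^2}\,\mathbf e_\rho+\eta\sqrt{1+\xi^2}\,\mathbf e_3}{\sqrt{\xi^2+\eta^2}},
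 \qquad\text{and}\qquad(\xi^2+\eta^2)^2|\nabla\n|^2=2\xi^2+\frac{1-\eta^2}{1+\xi^2}.
\]
This field changes sign across the disc $\{\xi=0\}$. The line field $\n\otimes\n$ is singular only on the unit circle, and belongs to $W^{1,p}_{\mathrm{loc}}$ for every $p<2$. By Jensen's inequality in $\eta$,
\begin{align*}
 \frac1{4\sqrt2\,\pi}\int_{\{\xi<R\}}|\nabla\n|
 &\leq\int_0^R\sqrt{\frac{(\xi^2+1/2)^2+1/12}{1+\xi^2}}\,\d\xi\\
 &\leq\int_0^R\Big(\xi^2+\frac12+\frac1{12(1+2\xi^2)}\Big)\frac{\d\xi}{\sqrt{1+\xi^2}}
 \leq\frac{R^2}2+\frac14+\frac\pi{48}.
\end{align*}
In the direction $\omega\in\S^2$, the ellipsoid $\{\xi=R\}$ lies at squared distance $R^2+1-\omega_3^2+\mathrm O(R^{-2})$ from the origin. As $|\nabla h|=\sqrt2/|x|$, we have
\[
 \frac1{4\sqrt2\,\pi}\int_{\{\xi<R\}}|\nabla h|=\frac{R^2}2+\frac13+\mathrm o(1).
\]
For large $|x|$, the field $v=\n$ satisfies
\begin{equation}\label{far}
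 |v-h|+|x|\,|\nabla v-\nabla h|\leq C|x|^{-2}.
\end{equation}
The set $\{\xi<R\}\setminus B_R$ has volume $\mathrm O(R)$, so we can replace the ellipsoid by the ball:
\begin{equation}\label{gain}
 \limsup_{R\to\infty}\int_{B_R}\big(|\nabla\n|-|\nabla h|\big)\leq\frac{\sqrt2\,\pi}{12}(\pi-4)<0 .
\end{equation}

It remains to match the boundary values. On $B_{2R}\setminus B_R$, let $v$ be the normalized linear interpolation, in $|x|$, between $\n$ on $\partial B_R$ and $h$ on $\partial B_{2R}$. It satisfies \eqref{far}. We expand $|\nabla v|$ about $\nabla h$ and integrate by parts. There are no boundary terms because $h$ has no radial derivative, and $-\div(\nabla h/|\nabla h|)=|\nabla h|h$. Hence
\[
 \int_{B_{2R}\setminus B_R}\big(|\nabla v|-|\nabla h|\big)=\int_{B_{2R}\setminus B_R}|\nabla h|\,h\cdot(v-h)+\mathrm O(R^{-2})=\mathrm O(R^{-2}),
\]
since $h\cdot(v-h)=-|v-h|^2/2$. By \eqref{gain}, for a fixed large $R$ we obtain a line field on $B_{2R}$ with trace $\Q_h$ and with smaller $1$-energy than $\Q_h$. Both energies are continuous functions of $p\in[1,2)$, so the strict inequality persists for $p$ close to $1$. Rescaling to $B_1$ completes the proof.
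\end{proof}

\end{document}
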